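\documentclass[letterpaper,11pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ba}{\backslash}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\opp}{\operatorname{i}}
\newcommand{\BR}{\operatorname{BR}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Leb}{\operatorname{Leb}}
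\newcommand{\m}{\mathsf m}
\newcommand{\tm}{\tilde{\mathsf m}}
\newcommand{\hG}{\hat\Gamma}

\begin{document}

\title[Rigidity and joinings of horospherical actions]{Rigidity and joinings of\\ horospherical actions in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend Ratner's joining and isomorphism theorems for horocycle flows to homogeneous spaces of infinite volume and arbitrary rank. For Zariski dense relatively Borel Anosov subgroups of infinite covolume, we show that every ergodic joining of two Burger-Roblin measures under the maximal horospherical subgroup comes from a common finite cover. Hence the horospherical action, as an abstract measurable dynamical system, determines the discrete subgroup up to conjugation and commensurability, together with its conformal measure. No homomorphism or boundary map between the two groups is assumed.

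The theorems hold for a larger class of hypertransverse subgroups with finite Bowen-Margulis-Sullivan measure, which gives new cases in rank one as well. We also prove a version for Anosov subgroups with respect to general parabolic subgroups. The proofs recover the limit set from the large scale pattern of returns of a horospherical orbit. They use neither mixing nor an ergodic theorem for the horospherical action.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ratner discovered that the horocycle flow of a hyperbolic surface of finite area remembers the surface, even when all structure except the measure is forgotten. Let $N<G=\PSL_2(\R)$ be the upper triangular unipotent subgroup.

\begin{theorem}[Ratner, \cite{Ra1}]\label{thm.ratner}
Let $\Ga_1,\Ga_2<G$ be lattices and $\Phi:\Ga_1\ba G\to\Ga_2\ba G$ an $N$-equivariant isomorphism of the Haar probability spaces. Then there are $g_0\in G$ and $z\in N$ such that $\Ga_2=g_0\Ga_1g_0^{-1}$ and $\Phi(\Ga_1x)=\Ga_2g_0xz$ a.e.
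\end{theorem}

She went on to classify the joinings of two horocycle flows \cite{Ra2}. For lattices in general Lie groups, the corresponding results are due to Witte \cite{Wit} and Ratner \cite{Ra3}.

In infinite volume, Flaminio-Spatzier \cite{FS} proved an analogue of Theorem \ref{thm.ratner} for geometrically finite real hyperbolic manifolds. Mohammadi-Oh \cite{MO} classified the joinings of Burger-Roblin measures for geometrically finite subgroups of $\PSL_2(\R)$ and $\PSL_2(\mathbb C)$. Their theorem was extended to $\operatorname{SO}(n,1)$ by Warren \cite{War}, under a restriction on the cusps, and to certain abelian covers of closed surfaces by Pan \cite{Pan}. All of these results concern rank one.

In higher rank, Burger-Roblin measures were introduced by Edwards-Lee-Oh \cite{ELO}. Their ergodic properties were established by Lee-Oh (\cite{LO1}, \cite{LO2}) for Anosov subgroups and by Kim \cite{Kim} for hypertransverse subgroups. Choi-Kim \cite{CK} then classified the horospherical invariant measures on the recurrence locus of a single such quotient. The paper \cite{Kim} also proves conformal measure rigidity, later generalized by Kim-Zimmer \cite{KZ}: a representation extends to the ambient group if its boundary map relates two conformal measures. Those rigidity theorems start from a homomorphism between the two discrete groups.

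\subsection*{Horospherical actions in general rank}
In this paper, we prove Ratner's two theorems in infinite volume and general rank. Here no homomorphism is given, and it has to be produced from the measurable dynamics.

Throughout, $G$ is a connected semisimple real algebraic group without compact factors. We fix a minimal parabolic subgroup $P=MAN$, a compatible Cartan decomposition $G=K(\exp\fa^+)K$ where $\fa=\operatorname{Lie}A$, and the Cartan projection $\mu:G\to\fa^+$. We write $\Pi$ for the set of simple roots, $\opp$ for the opposition involution, and $Z(N)$ for the center of $N$. For $\theta\subset\Pi$, the standard parabolic subgroup is $P_\theta=N_\theta S_\theta A_\theta$, with $P_\Pi=P$. We set $\F_\theta=G/P_\theta$ and $\F=\F_\Pi$.

Let $\theta=\opp(\theta)$. A discrete subgroup $\Ga<G$ is \emph{$\theta$-transverse} if $\alpha(\mu(\ga))\to\infty$ as $\ga\to\infty$ in $\Ga$ for every $\alpha\in\theta$, and distinct points of its limit set $\La\subset\F_\theta$ are in general position. Following \cite{Kim}, it is \emph{$\theta$-hypertransverse} if, in addition, $\La$ is equivariantly homeomorphic to the limit set of a properly discontinuous isometric action of $\Ga$ on a proper geodesic Gromov hyperbolic space. Rank one discrete subgroups and (relatively) Anosov subgroups have this property.

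We will assume that $\La\ne\F_\theta$. This is automatic unless $G$ has rank one (Lemma \ref{lem.isolated}), and among relatively Anosov subgroups it excludes only the rank one lattices.

\subsection*{Conformal measures of finite type}
Let $\Ga<G$ be Zariski dense and $\Pi$-transverse. The Iwasawa cocycle $\sigma:G\times\F\to\fa$ is given by $gk\in K\exp(\sigma(g,kP))N$ for $k\in K$. For $\psi\in\fa^*$, a probability measure $\nu$ on $\F$ is \emph{$(\Ga,\psi)$-conformal} if
$$\nu(\ga B)=\int_Be^{-\psi(\sigma(\ga,\xi))}d\nu(\xi)\quad\text{for all }\ga\in\Ga\text{ and all Borel }B\subset\F.$$
It is of \emph{divergence type} if $\psi(\mu(\ga))\to+\infty$ as $\ga\to\infty$ and $\sum_{\ga\in\Ga}e^{-\psi(\mu(\ga))}=\infty$. In that case $\nu$ is the only $(\Ga,\psi)$-conformal measure, and its support is $\La$ \cite{KOW}. The \emph{Burger-Roblin measure} $m_\nu^{\BR}$ on $\Ga\ba G$ is induced by the measure $e^{\psi(u)}d\hat\nu(k)\,du\,dn$ on $G=K(\exp\fa)N$, where $\hat\nu$ is the $M$-invariant lift of $\nu$ to $K$.

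Let $\La^{(2)}$ be the set of pairs of distinct points of $\La$, and let $\Omega_\psi$ be the quotient of $\La^{(2)}\times\R$ by the action
$$\ga(\xi,\eta,s)=(\ga\xi,\ga\eta,s+\psi(\sigma(\ga,\xi))).$$
For $\nu$ of divergence type, this action is properly discontinuous and $\Omega_\psi$ carries the Bowen-Margulis-Sullivan measure. It lies in the class of $\nu\otimes\nu_{\opp}\otimes ds$, where $\nu_{\opp}$ is the $(\Ga,\psi\circ\opp)$-conformal measure. It is invariant and ergodic under translation in $s$ (\cite{CZZ1}, \cite{KOW}).

\begin{definition}\label{def.finite}
A $(\Ga,\psi)$-conformal measure of divergence type is of \emph{finite type} if
\begin{itemize}
\item its Bowen-Margulis-Sullivan measure on $\Omega_\psi$ is finite; and
\item $\psi$ and the highest root of each simple factor of $G$ are positive on the nonzero vectors of the asymptotic cone of $\mu(\Ga)$.
\end{itemize}
\end{definition}

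\begin{example}
If $\Ga$ is $\Pi$-Anosov or relatively $\Pi$-Anosov, then \emph{every} conformal measure of divergence type is of finite type. The first condition is a theorem of Kim-Oh \cite{KO}. The second follows from a theorem of Canary-Zhang-Zimmer \cite{CZZ2}: for such $\Ga$, a linear form which tends to $+\infty$ along $\mu(\Ga)$ is positive on the nonzero vectors of the asymptotic cone. This covers the Zariski dense Hitchin and cusped Hitchin groups. In rank one the second condition is automatic, so finite type just means that the Bowen-Margulis-Sullivan measure is finite.
\end{example}

\subsection*{Classification of joinings}
For $i=1,2$, let $\Ga_i<G$ be a Zariski dense $\Pi$-hypertransverse subgroup with limit set $\La_i\ne\F$, and let $\nu_i$ be a $(\Ga_i,\psi_i)$-conformal measure of finite type. By \cite[Theorems 1.12 and 1.13]{Kim}, $m^{\BR}_{\nu_i}$ is $NM$-ergodic and has finitely many $N$-ergodic components. There is only one component when $P$ is connected.

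By a \emph{joining} of $m_{\nu_1}^{\BR}$ and $m_{\nu_2}^{\BR}$, we mean a nonzero measure on $\Ga_1\ba G\times\Ga_2\ba G$, invariant under the diagonal $N$-action, whose $i$-th marginal is a Radon measure absolutely continuous with respect to $m_{\nu_i}^{\BR}$ for $i=1,2$. Our main result is the following.

\begin{theorem}[Classification of joinings]\label{thm.main}
Let $\m$ be an ergodic joining of $m_{\nu_1}^{\BR}$ and $m_{\nu_2}^{\BR}$. Then there exist $g_0\in G$ and $z\in Z(N)$ such that
\begin{enumerate}
\item $\Delta:=\Ga_1\cap g_0^{-1}\Ga_2g_0$ has finite index in both $\Ga_1$ and $g_0^{-1}\Ga_2g_0$;
\item $\psi_1=\psi_2$, and $(g_0)_*\nu_1$ is equivalent to $\nu_2$;
\item up to a constant multiple, $\m$ is the image of an $N$-ergodic component of the Burger-Roblin measure of $\nu_1$ on $\Delta\ba G$ under
$$\Delta x\mapsto(\Ga_1x,\ \Ga_2g_0xz).$$
\end{enumerate}
\end{theorem}

The diagonal copy of $N$ is not horospherical in $G\times G$, so this does not follow from the classification of horospherical invariant measures. For $\Pi$-Anosov subgroups the two results combine. By \cite{CK}, every ergodic $N$-invariant Radon measure on $\mathcal E_i=\{\Ga_ix:xP\in\La_i\}$ is a multiple of a component of a Burger-Roblin measure. Hence Theorem \ref{thm.main} describes all ergodic invariant measures on $\mathcal E_1\times\mathcal E_2$ with Radon marginals.

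\subsection*{Rigidity theorems}
Applying Theorem \ref{thm.main} to the graph of an isomorphism, we obtain the analogue of Theorem \ref{thm.ratner}.

\begin{theorem}[Isomorphism rigidity]\label{thm.iso}
Let
$$\Phi:(\Ga_1\ba G,m_{\nu_1}^{\BR})\to(\Ga_2\ba G,m_{\nu_2}^{\BR})$$
be an $N$-equivariant measurable isomorphism preserving the measure classes. Then $\psi_1=\psi_2$, and there is $g_0\in G$ such that $g_0\Ga_1g_0^{-1}$ is commensurable with $\Ga_2$ and $(g_0)_*\nu_1$ is equivalent to $\nu_2$.

If $P$ is connected, or if $\Phi$ is also $M$-equivariant, then
$$\Ga_2=g_0\Ga_1g_0^{-1}\quad\text{and}\quad\Phi(\Ga_1x)=\Ga_2g_0xz\quad\text{a.e.,}$$
where $z\in Z(N)$ is constant on each $N$-ergodic component.
\end{theorem}

A single Anosov subgroup of higher rank has a continuum of conformal measures, which are mutually singular (\cite{LO1}, \cite{Kim}). The associated dynamical systems turn out to be unrelated in a much stronger sense.

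\begin{corollary}[Disjointness]
If $\psi_1\ne\psi_2$, then $m_{\nu_1}^{\BR}$ and $m_{\nu_2}^{\BR}$ have no ergodic joining. In particular, the two $N$-actions are not isomorphic, even when $\Ga_1=\Ga_2$.
\end{corollary}

\begin{remark}
To our knowledge, Theorems \ref{thm.main} and \ref{thm.iso} are new for all higher rank groups to which they apply. In rank one, they cover all geometrically finite Zariski dense subgroups of infinite covolume, and also geometrically infinite ones with $\La\neq\F$ and finite Bowen-Margulis-Sullivan measure. We do not know whether finite type can be weakened to divergence type.
\end{remark}

\subsection*{General parabolic subgroups}
For Anosov subgroups, we also treat the $\theta$-horospherical foliation $G/N_\theta S_\theta$.

\begin{theorem}\label{thm.theta}
Suppose that $\theta=\opp(\theta)$ contains a root of every simple factor of $G$, and set $H=N_\theta S_\theta$. For $i=1,2$, let $\Ga_i<G$ be a Zariski dense $\theta$-Anosov subgroup with limit set $\La_i\ne\F_\theta$. Let $\m\ne0$ be an $H$-invariant ergodic measure on $\Ga_1\ba G\times\Ga_2\ba G$ whose marginals are Radon measures supported in $\{\Ga_ix:xP_\theta\in\La_i\}$. Then there is $g_0\in G$ such that $g_0\Ga_1g_0^{-1}$ is commensurable with $\Ga_2$ and $\m$ is concentrated on
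$$\{(\Ga_1x,\Ga_2g_0xh):x\in G,\ h\in H\}.$$
\end{theorem}

\subsection*{On the proofs}
The arguments in \cite{Ra2} and \cite{MO} combine polynomial divergence with a pointwise ergodic theorem for $N$. In our setting $N$ is usually non-abelian, the measure is infinite, and the averaging sets adapted to $\Ga_1$ and $\Ga_2$ may have different shapes. We take another route.

The set of $n\in N$ for which $\Ga_1xn$ lies in a given compact set looks, at large scales, like a piece of $\La_1$. For a typical point $(\Ga_1x,\Ga_2y)$ of a joining, the two orbits return to compact sets together, so $\La_1$ must be visible inside $\La_2$ and conversely. We make this precise by a covering argument on $G/N$ (Proposition \ref{prop.cover}), and deduce that a translate of $\La_1$ equals $\La_2$. After a conjugation, both groups then lie in the stabilizer $\hG$ of the common limit set, which is discrete. Moreover, the relative position of $x$ and $y$ in $\hG\ba G$, renormalized along the ray towards $xP$, tends to the base point whenever it is close to it. For Anosov subgroups this essentially finishes the proof.

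In general, the relative position could jump during a long excursion outside compact sets. To exclude this, we cut the ray into three pieces and permute them, so that the two orbits separate at a time when they are in a compact set (Proposition \ref{prop.central}). The permutation changes the Busemann cocycle by a bounded amount, and it distorts measure only boundedly after averaging over the cuts.

Moving points of $G/N$ by inserting a group element along a conical ray is an idea from the essential subgroup arguments of \cite{Rob}, \cite{LO1}, \cite{Kim} and from the measure classification of \cite{CK}. The way we avoid a doubling condition is modeled on the maximal function of Nazarov-Treil-Volberg \cite{NTV}. The permutation of pieces is a variant of the classical cyclic shift argument for random walk bridges.

\subsection*{Organization}
Section \ref{sec.pre} sets up a linear model for $\F_\theta$, and Section \ref{sec.ret} studies returns of limit points. The covering argument is in Section \ref{sec.cover}. In Section \ref{sec.limit}, we apply it to joinings and prove Theorem \ref{thm.theta}. Section \ref{sec.exc} deals with excursions. Theorems \ref{thm.main} and \ref{thm.iso} are proved in Section \ref{sec.proof}.

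\section{Preliminaries}\label{sec.pre}

In Sections \ref{sec.pre}--\ref{sec.limit}, we fix $\theta=\opp(\theta)$ containing a root of every simple factor of $G$. Let $\fa_\theta=\operatorname{Lie}A_\theta$. We denote by $\mu_\theta$ and $\sigma:G\times\F_\theta\to\fa_\theta$ the projections to $\fa_\theta$ of the Cartan projection and the Iwasawa cocycle, so that
$$\sigma(gh,\xi)=\sigma(g,h\xi)+\sigma(h,\xi).$$
Multiplying $g$ on either side by elements of a compact set changes $\mu(g)$ by a bounded amount \cite{Ben}.

\subsection*{A linear model}
Let $\fn_\theta=\operatorname{Lie}N_\theta$ and $d=\dim\fn_\theta$. The Killing form induces a $G$-invariant bilinear form $B$ on $\wedge^d\fg$. Together with the Cartan involution, it also induces $K$-invariant Euclidean norms on $\fg$ and $\wedge^d\fg$, and $|B(v,v')|\le\|v\|\|v'\|$. For $\xi=gP_\theta$, let $v(\xi)$ be a unit vector in the line $\wedge^d\Ad(g)\fn_\theta$. Let $V$ be the span of these vectors.

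The highest weight $\omega\in\fa_\theta^*$ of $V$ is the sum of the roots in $\fn_\theta$, with multiplicity. Its weight space is a line, and each other weight is obtained from $\omega$ by subtracting a nonempty sum of roots in $\fn_\theta$. We set
\begin{align*}
|g|&:=\log\|g\|_V=\omega(\mu(g)),\\
b(g,\xi)&:=\log\|gv(\xi)\|=\omega(\sigma(g,\xi)),\\
D(\xi,\eta)&:=|B(v(\xi),v(\eta))|\in[0,1].
\end{align*}
The function $|\cdot|$ is subadditive. By our assumptions on $\theta$, it is proper on $G$ and $|g^{-1}|=|g|$. The function $D$ is continuous, and it is positive exactly on pairs in general position. The invariance of $B$ gives
\begin{equation}\label{eq.D}
D(g\xi,g\eta)=e^{-b(g,\xi)-b(g,\eta)}D(\xi,\eta).
\end{equation}

The fundamental weights $\omega_\alpha$, $\alpha\in\theta$, form a basis of $\fa_\theta^*$ in which $\omega$ has positive coefficients. They satisfy $\omega_\alpha(\sigma(g,\xi))\le\omega_\alpha(\mu(g))$ \cite{Qui}. Hence there is $C>0$ with
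\begin{equation}\label{eq.shadow}
\|\mu_\theta(g)-\sigma(g,\xi)\|\le C\,(|g|-b(g,\xi))\quad\text{for all }g\in G,\ \xi\in\F_\theta.
\end{equation}

\subsection*{Convergence to the limit set}
For each $g\in G$, choose $k\in K$ with $g\in k(\exp\fa^+)K$. Set $g^+=kP_\theta$ and $g^-=(g^{-1})^+$. We write $g_n\to\xi$ if $\alpha(\mu(g_n))\to\infty$ for all $\alpha\in\theta$ and $g_n^+\to\xi$. If $g_n\to\xi$ and $g_n^{-1}\to\eta$, the Cartan decomposition shows that, along a subsequence,
\begin{equation}\label{eq.rankone}
e^{-|g_n|}g_n\longrightarrow\pm B(v(\eta),\cdot\,)\,v(\xi)\quad\text{in }\operatorname{End}(V).
\end{equation}
If $g_n\to\xi$, then $gg_nc_n\to g\xi$ for every $g\in G$ and every bounded sequence $c_n\in G$.

Let $\Ga<G$ be a Zariski dense $\theta$-transverse subgroup. Every unbounded sequence in $\Ga$ has a subsequence converging to a point of the limit set $\La$. The set $\La$ is compact, perfect, $\Ga$-minimal and Zariski dense in $\F_\theta$ \cite{Ben}. In particular, $v(\La)$ spans $V$.

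\begin{lemma}\label{lem.two}
For every $c>0$ there is $C>0$ such that, for all $\ga\in\Ga$ and all $\xi,\eta\in\La$ with $D(\xi,\eta)\ge c$,
$$\max\{b(\ga,\xi),b(\ga,\eta)\}\ge|\ga|-C.$$
\end{lemma}

\begin{proof}
Otherwise \eqref{eq.rankone} and compactness give $\xi,\eta,\zeta\in\La$ with $D(\xi,\eta)\ge c$ and $D(\zeta,\xi)=D(\zeta,\eta)=0$. Transversality forces $\xi=\zeta=\eta$, which is absurd.
\end{proof}

\subsection*{Symmetries of the limit set}

\begin{lemma}\label{lem.isolated}
If $\La\ne\F_\theta$, then $e$ is isolated in the semigroup
$$\mathcal S=\{g\in G:g\La\subset\La\}.$$
In particular, the stabilizer of $\La$ in $G$ is discrete. Moreover, $\La=\F_\theta$ is possible only if $G$ has rank one.
\end{lemma}

\begin{proof}
Suppose that $\exp X_n\in\mathcal S$ with $0\ne X_n\to0$. We may assume that $X_n/\|X_n\|\to X$. Since $\mathcal S$ is a closed semigroup, $\exp(tX)\in\mathcal S$ for all $t\ge0$. The same holds for each element of $\Ad(\Ga)X$. By Zariski density, these elements span a nonzero ideal $\fg'$. Taking products of exponentials of a basis, we see that $\mathcal S$ contains a nonempty open subset of the corresponding normal subgroup $G'$. So $\La$ contains a nonempty open subset $O$ of a $G'$-orbit.

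Take $kP_\theta\in O$, a root $\alpha\in\theta$ of $\fg'$, and $0\ne E\in\fg_{-\alpha}$. For small $t\ne0$, the point $k\exp(tE)P_\theta$ lies in $O-\{kP_\theta\}$. It is therefore in general position with $kP_\theta$, which means that
$$\Ad(\exp tE)(\operatorname{Lie}P_\theta)\cap\fn_\theta=0.$$
But $\exp(tE)$ normalizes the sum of the positive root spaces other than $\fg_\alpha$ and $\fg_{2\alpha}$. Hence $\fn_\theta=\fg_\alpha+\fg_{2\alpha}$. As $\fn_\theta$ contains the highest root space of every simple factor, $G$ is simple of rank one. Then $O$ is open in $\F_\theta$, so $\La$ is open by minimality, and $\La=\F_\theta$.

If $\La=\F_\theta$, then $\mathcal S=G$, and the same argument shows that $G$ has rank one.
\end{proof}

For subsets $L_j\subset\F_\theta$, we denote by $\liminf L_j$ the set of limits of convergent sequences $\la_j\in L_j$.

\begin{lemma}\label{lem.bounded}
Let $\La_1,\La_2$ be the limit sets of two Zariski dense $\theta$-transverse subgroups, and let $k_j\in G$ satisfy $\La_1\subset\liminf k_j^{-1}\La_2$. Suppose that there are $\zeta_j,\eta_j\in\La_2$ such that $\inf_jD(\zeta_j,\eta_j)>0$ and both $b(k_j^{-1},\zeta_j)$ and $b(k_j^{-1},\eta_j)$ are bounded above. Then $k_j$ is a bounded sequence.
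\end{lemma}

\begin{proof}
Let $\la\in\La_1$ and choose $\la_j\to\la$ with $k_j\la_j\in\La_2$. By compactness and transversality, there are $c>0$ and $o_j\in\{\zeta_j,\eta_j\}$ with $D(k_j\la_j,o_j)\ge c$. Then
$$c\,\|k_jv(\la_j)\|\le|B(k_jv(\la_j),v(o_j))|=|B(v(\la_j),k_j^{-1}v(o_j))|\le e^{b(k_j^{-1},o_j)}.$$
Apply this to finitely many $\la$ for which the vectors $v(\la)$ form a basis of $V$. It follows that $\|k_j\|_V$ is bounded.
\end{proof}

\section{Returns of limit points}\label{sec.ret}

Let $\Ga<G$ be a Zariski dense $\theta$-transverse subgroup. For $\xi\in\La$ and $\ga\in\Ga$, set
$$a_\xi(\ga):=\sigma(\ga,\ga^{-1}\xi)=-\sigma(\ga^{-1},\xi)\quad\text{and}\quad t_\xi(\ga):=\omega(a_\xi(\ga))\le|\ga|.$$
The following is a convenient way of saying that $\xi$ lies in a shadow of $\ga$.

\begin{definition}
For $R>0$, we call $\ga$ an \emph{$R$-return} of $\xi$ if $t_\xi(\ga)\ge|\ga|-R$. We call $t_\xi(\ga)$ its \emph{time}.
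\end{definition}

For an $R$-return $\ga$ of $\xi$, \eqref{eq.shadow} gives $a_\xi(\ga)=\mu_\theta(\ga)+O(R)$, and \eqref{eq.D} gives
\begin{equation}\label{eq.sep}
D(\ga^{-1}\xi,\ga^{-1}\eta)=e^{t_\xi(\ga)-b(\ga^{-1},\eta)}D(\xi,\eta)\ge e^{-R}D(\xi,\eta)\quad\text{for all }\eta\in\La.
\end{equation}
By \eqref{eq.rankone}, any sequence of distinct $R$-returns of $\xi$ converges to $\xi$. The next lemma expresses the familiar nesting of shadows (cf. \cite{CZZ1}).

\begin{lemma}\label{lem.nest}
For every $R>0$ there is $C(R)>0$ with the following property. If $\ga,\ga'$ are $R$-returns of $\xi\in\La$ and $t_\xi(\ga)\le t_\xi(\ga')$, then $g=\ga^{-1}\ga'$ is a $C(R)$-return of $\ga^{-1}\xi$, with time $t_\xi(\ga')-t_\xi(\ga)$. Consequently:
\begin{enumerate}
\item $a_\xi(\ga')-a_\xi(\ga)=\mu_\theta(g)+O(1)$;
\item $\xi$ has $O(1)$ $R$-returns with time in any given unit interval.
\end{enumerate}
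The implied constants depend only on $\Ga$ and $R$.
\end{lemma}

\begin{proof}
There is $c_0>0$, independent of $\xi$, such that $D(\xi,\eta)\ge c_0$ for some $\eta\in\La$. Put $\xi'=\ga'^{-1}\xi$ and $\eta'=\ga'^{-1}\eta$. By \eqref{eq.sep}, both $D(\xi',\eta')$ and $D(g\xi',g\eta')$ are at least $c_0e^{-R}$. The cocycle relation gives $\sigma(g,\xi')=a_\xi(\ga')-a_\xi(\ga)$, and so $b(g,\xi')\ge0$. By \eqref{eq.D}, it follows that $b(g,\eta')\le R-\log c_0$. Now Lemma \ref{lem.two} yields $|g|\le b(g,\xi')+C(R)$, which is the first claim. Then (1) follows from \eqref{eq.shadow}, and (2) from the discreteness of $\Ga$.
\end{proof}

\subsection*{Connecting elements}

\begin{lemma}\label{lem.connect}
Let $U\subset\F_\theta$ be an open set meeting $\La$. There is $R_1>0$ such that for all $\zeta\in\La$ and all $\ga\in\Ga$ with $|\ga|\ge R_1$, some $f\in\Ga$ with $|f|\le R_1$ satisfies
$$(\ga f)^-\in U\quad\text{and}\quad b(\ga f,\zeta)\ge|\ga f|-R_1.$$
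\end{lemma}

\begin{proof}
Suppose that $(\zeta_n,\ga_n)$ is a counterexample for $R_1=n$. We may assume that $\zeta_n\to\zeta$ and $\ga_n^{-1}\to\eta\in\La$. Since $\La$ is minimal and perfect, there is $f\in\Ga$ with $f^{-1}\eta\in U-\{\zeta\}$. Then $(\ga_nf)^-\to f^{-1}\eta$, and by \eqref{eq.rankone}
$$e^{b(\ga_nf,\zeta_n)-|\ga_nf|}\to D(f^{-1}\eta,\zeta)>0.$$
This is a contradiction for large $n$.
\end{proof}

\section{A covering argument on horospherical foliations}\label{sec.cover}

Let $\Ga<G$ be a Zariski dense $\theta$-transverse subgroup, acting on $\La\times\fa_\theta$ by $\ga(\xi,u)=(\ga\xi,u+\sigma(\ga,\xi))$. In this section, $Y$ is a standard Borel $\Ga$-space with an invariant measure $\tm$ and an equivariant Borel map
$$Y\to\La\times\fa_\theta,\qquad p\mapsto(\xi(p),\tau(p)).$$
We assume that
\begin{equation}\label{eq.finite}
Y_L:=\{p\in Y:\|\tau(p)\|\le L\}\quad\text{has finite measure for every }L>0.
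\end{equation}
A return of $p$ means a return of $\xi(p)$. The \emph{height} of $p$ is $h(p):=-\omega(\tau(p))$, so that
$$h(\ga^{-1}p)=h(p)+t_{\xi(p)}(\ga).$$

We call a map $\phi:E\to Y$, defined on a Borel subset of $Y$, \emph{piecewise in $\Ga$} if $\phi(p)=\ga(p)p$ for a Borel function $\ga:E\to\Ga$. For such a map, the invariance of $\tm$ gives
\begin{equation}\label{eq.transport}
\tm(E)=\int_Y\#\phi^{-1}(p')\,d\tm(p').
\end{equation}

The following proposition replaces the ergodic theorem. It says that from every sufficiently high return of a typical point, one can descend in any prescribed direction to a point where a given function is bounded.

\begin{proposition}\label{prop.cover}
Let $F:Y\to[0,\infty)$ be a Borel function. Then $\tm$-a.e. $p\in Y$ has the following property. For every $R>0$, every sequence $\ga_j$ of distinct $R$-returns of $p$, and every open set $U\subset\F_\theta$ meeting $\La$, there are $u_j\in\Ga$, for all large $j$, such that
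$$|u_j|\to\infty,\qquad u_j^-\in U,\qquad\sup_jF(u_j\ga_j^{-1}p)<\infty.$$
\end{proposition}

\begin{proof}
It suffices to treat countably many $R$ and $U$. So we fix $R$ and $U$, and consider $p\in Y_L$ for a fixed $L$. Write $q\preceq_Cq'$ if $q'=\ga^{-1}q$ for a $C$-return $\ga$ of $q$. By the cocycle relation and the subadditivity of $|\cdot|$,
\begin{equation}\label{eq.trans}
q\preceq_Cq'\preceq_{C'}q''\quad\Longrightarrow\quad q\preceq_{C+C'}q''.
\end{equation}
Let $R_1$ be given by Lemma \ref{lem.connect}, and let $C_1=C(R_1)$ be given by Lemma \ref{lem.nest}. Fix an integer $n_0\ge R_1+\|\omega\|L$.

Suppose that $p\in Y_L$, that $\ga$ is an $(R+C_1)$-return of $p$, and that $q=\ga^{-1}p$ has height at least $n_0$. Then $|\ga|\ge R_1$, so Lemma \ref{lem.connect} provides an element $f$ for the pair $(\xi(q),\ga)$. By \eqref{eq.shadow}, both $\sigma(\ga,\xi(q))$ and $\sigma(\ga f,\xi(q))$ are within a bounded distance of $\mu_\theta(\ga)$. Hence
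\begin{equation}\label{eq.insert}
\ga fq\in Y_{L'},\qquad(\ga f)^-\in U,\qquad\ga f\text{ is an $R_1$-return of }\ga fq,
\end{equation}
where $L'$ depends only on $L$, $R$ and $U$.

For $T>0$, let $Q$ be the set of $q\in Y$ for which there is no $u\in\Ga$ with $u^-\in U$, $uq\in Y_{L'}$ and $F(uq)\le T$. Set $Q_n=Q\cap\{n\le h<n+1\}$. For $n_1\ge n_0$, let
$$E=\{p\in Y_L:p\preceq_Rq\text{ for some }q\in Q_{n_0}\cup\dots\cup Q_{n_1}\}.$$

\medskip
\noindent\textbf{Claim.} We have $\tm(E)\le C\,\tm(Y_{L'}\cap\{F>T\})$, with $C$ independent of $T$ and $n_1$.
\medskip

We select Borel subsets $Q_n'\subset Q_n$ by downward induction. Let $Q'_{n_1}=Q_{n_1}$. For $n<n_1$, let $Q'_n$ consist of the $q\in Q_n$ for which there is no $q'\in Q'_{n+1}\cup\dots\cup Q'_{n_1}$ with $q\preceq_{C_1}q'$. By \eqref{eq.trans}, every $p\in E$ has an $(R+C_1)$-return $\ga$ such that $q=\ga^{-1}p$ lies in some $Q_n'$. Choose such a $\ga$, and then $f$ as in \eqref{eq.insert}, each time taking the first one in an enumeration of $\Ga$. Set $\phi(p)=\ga fq$. The map $\phi$ is piecewise in $\Ga$. Since $q\in Q$, it takes values in $Y_{L'}\cap\{F>T\}$.

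Suppose that a point $p'$ arises in two ways, $p'=\ga f q=\ga'f'q'$, with $h(q)\le h(q')$. Both $\ga f$ and $\ga'f'$ are $R_1$-returns of $p'$, so $q\preceq_{C_1}q'$ by Lemma \ref{lem.nest}. By the selection rule, $q$ and $q'$ lie in the same $Q'_n$. Thus the times of these two returns differ by less than one. By Lemma \ref{lem.nest}(2), the point $p'$ determines $\ga f$ up to boundedly many choices. The same is true of $f$, and hence of $p=\ga(\ga f)^{-1}p'$. The claim now follows from \eqref{eq.transport}.

\medskip
Let $n_1\to\infty$ and then $T\to\infty$. By \eqref{eq.finite}, for a.e. $p\in Y_L$ there is $T$ such that no $R$-return $\ga$ of $p$ with $h(\ga^{-1}p)\ge n_0$ has $\ga^{-1}p\in Q$. This provides the elements $u_j$. Finally,
$$|u_j|\ge h(\ga_j^{-1}p)-h(u_j\ga_j^{-1}p)\to\infty,$$
because $u_j\ga_j^{-1}p\in Y_{L'}$.
\end{proof}

\section{Joinings and limit sets}\label{sec.limit}

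Let $\Ga_1,\Ga_2<G$ be Zariski dense $\theta$-transverse subgroups with limit sets $\La_i\ne\F_\theta$. Let $H=N_\theta S_\theta$; when $\theta=\Pi$, we also allow $H=N$. In this section, $\m$ is a nonzero $H$-invariant measure on $\Ga_1\ba G\times\Ga_2\ba G$ whose marginals are Radon measures supported in $\{\Ga_ix:xP_\theta\in\La_i\}$.

\subsection*{The dual action}
Lift $\m$ to $G\times\Ga_2\ba G$ and change variables by $(x,\Ga_2y)\mapsto(x,\Ga_2yx^{-1})$. Then $H$ acts only on the first coordinate. As $H$ is unimodular, we obtain a measure $\tm$ on
$$Y:=\{xH\in G/H:xP_\theta\in\La_1\}\times\Ga_2\ba G$$
which is invariant under the $\Ga_1$-action
$$\ga(xH,\Ga_2g)=(\ga xH,\Ga_2g\ga^{-1}).$$
For $p=(xH,\Ga_2g)$, we set
$$\xi(p)=xP_\theta,\qquad\tau(p)=\sigma(x,P_\theta),\qquad F(p)=\min_{\delta\in\Ga_2}|\delta g|.$$
The map $xH\mapsto(xP_\theta,\sigma(x,P_\theta))$ is proper and the first marginal of $\m$ is Radon. Therefore \eqref{eq.finite} holds, and Section \ref{sec.cover} applies with $\Ga=\Ga_1$.

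We always write $g=yx^{-1}$, $\xi_1=xP_\theta$ and $\xi_2=yP_\theta=g\xi_1$. The phrase ``almost every'' refers to $\tm$, or equivalently to the lift of $\m$ to $G\times G$. Our hypotheses are symmetric in the two factors.

\subsection*{Recovering the limit set}

\begin{proposition}\label{prop.contain}
For a.e. $(x,y)$, every $R>0$, and every sequence $\ga_j\in\Ga_1$ of distinct $R$-returns of $\xi_1$,
$$\La_1\subset\liminf\,(g\ga_j)^{-1}\La_2.$$
\end{proposition}

\begin{proof}
Let $U$ be an open set meeting $\La_1$. It suffices to show that every subsequence has a further subsequence along which some points of $(g\ga_j)^{-1}\La_2$ converge to a point of $\overline U$. Let $u_j$ be given by Proposition \ref{prop.cover}. Then $g\ga_ju_j^{-1}\in\Ga_2c_j$ for a bounded sequence $c_j\in G$, and hence
$$(g\ga_j)^{-1}\La_2=u_j^{-1}c_j^{-1}\La_2.$$
Pass to a subsequence so that $c_j\to c$, $u_j^{-1}\to\zeta\in\overline U$ and $u_j\to\eta$. As $v(\La_2)$ spans $V$, there is $\la\in\La_2$ with $D(\eta,c^{-1}\la)>0$. By \eqref{eq.rankone}, $u_j^{-1}c_j^{-1}\la\to\zeta$.
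\end{proof}

Consider the closed set
$$\mathcal G:=\{k\in G:k\La_1=\La_2\}.$$

\begin{proposition}\label{prop.sync}
The following holds for a.e. $(x,y)$, with $p=(xH,\Ga_2g)$. Let $R>0$ and let $\ga_j\in\Ga_1$ be distinct $R$-returns of $\xi_1$.
\begin{enumerate}
\item If $\xi_2$ has $R$-returns $\delta_j\in\Ga_2$ such that $t_{\xi_1}(\ga_j)-t_{\xi_2}(\delta_j)$ is bounded, then $F(\ga_j^{-1}p)$ is bounded.
\item If $F(\ga_j^{-1}p)$ is bounded, then every accumulation point of $\Ga_2g\ga_j$ in $\Ga_2\ba G$ belongs to $\Ga_2\ba\mathcal G$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Set $k_j=\delta_j^{-1}g\ga_j$. By Proposition \ref{prop.contain}, $\La_1\subset\liminf k_j^{-1}\La_2$. Fix $\eta\in\La_2-\{\xi_2\}$ and put $\zeta_j=\delta_j^{-1}\xi_2$ and $\eta_j=\delta_j^{-1}\eta$. By \eqref{eq.sep}, $\inf_jD(\zeta_j,\eta_j)>0$. The equality in \eqref{eq.sep} and the bound $D\le1$ also give
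$$b(\delta_j^{-1},\eta)\ge t_{\xi_2}(\delta_j)+\log D(\xi_2,\eta).$$
Since $k_j^{-1}\delta_j^{-1}=\ga_j^{-1}g^{-1}$, the cocycle relation yields
\begin{align*}
b(k_j^{-1},\zeta_j)&=b(g^{-1},\xi_2)-t_{\xi_1}(\ga_j)+t_{\xi_2}(\delta_j),\\
b(k_j^{-1},\eta_j)&\le|\ga_j|+|g|-t_{\xi_2}(\delta_j)-\log D(\xi_2,\eta).
\end{align*}
Both are bounded above, so $k_j$ is bounded by Lemma \ref{lem.bounded}.

(2) Write $g\ga_j=\delta_jk_j$ with $\delta_j\in\Ga_2$ and $k_j$ bounded, and pass to a subsequence with $k_j\to k$ and with the $\delta_j$ distinct. Proposition \ref{prop.contain} gives $\La_1\subset k^{-1}\La_2$. We have $|\delta_j|=|\ga_j|+O(1)$ and $t_{\xi_2}(\delta_j)=t_{\xi_1}(\ga_j)+O(1)$. So the $\delta_j$ are $R'$-returns of $\xi_2$ for some $R'$. Now apply Proposition \ref{prop.contain} with the two factors exchanged. Since $(g^{-1}\delta_j)^{-1}\La_1=k_j\La_1$, we get $\La_2\subset k\La_1$.
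\end{proof}

\subsection*{Displacements}
Suppose that $\mathcal G$ contains an element $k$. Replacing $\Ga_2$ by $k^{-1}\Ga_2k$ and $y$ by $k^{-1}y$, we may then assume that
\begin{equation}\label{eq.normal}
\La_1=\La_2=:\La.
\end{equation}
Now $\mathcal G$ is the stabilizer $\hG$ of $\La$. It contains $\Ga_1$ and $\Ga_2$, and it is discrete by Lemma \ref{lem.isolated}.

Let $\fg=\bigoplus_i\fg_i$ be the decomposition into simple ideals. From now on we use the norm $\|X\|=\max_i\|X_i\|$ on $\fg$, where $X_i$ is the component of $X$ in $\fg_i$. By Lemma \ref{lem.isolated}, there is $r_0>0$ such that, on the ball $\{\|X\|\le r_0\}$, the map $X\mapsto\hG\exp X$ is injective and $(\exp X)\La\subset\La$ holds only for $X=0$.

If $q=(xH,\Ga_2g)\in Y$ and $g\in\hG\exp X$ with $\|X\|\le r_0$, we say that $q$ has \emph{displacement} $X(q):=X$. Otherwise $X(q)$ is undefined. Since $\Ga_1\subset\hG$, for $w\in\Ga_1$ we have
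\begin{equation}\label{eq.propagate}
X(wq)=\Ad(w)X(q)\quad\text{whenever $X(q)$ is defined and }\|\Ad(w)X(q)\|\le r_0.
\end{equation}

\begin{corollary}\label{cor.small}
Assume \eqref{eq.normal}. The following holds for a.e. $p\in Y$, every $R>0$, and every sequence $\ga_j$ of distinct $R$-returns of $p$.
\begin{enumerate}
\item If $F(\ga_j^{-1}p)$ is bounded, then $X(\ga_j^{-1}p)$ is defined for all large $j$.
\item If $X(\ga_j^{-1}p)$ is defined for all large $j$, then it tends to $0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim follows from Proposition \ref{prop.sync}(2). If $X$ is an accumulation point of $X(\ga_j^{-1}p)$, then $\La\subset\exp(-X)\La$ by Proposition \ref{prop.contain}. Hence $X=0$ by the choice of $r_0$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm.theta}}
A $\theta$-Anosov subgroup $\Ga$ is word hyperbolic. Its Gromov boundary is equivariantly homeomorphic to its limit set, and under this identification convergence in $\Ga\cup\partial\Ga$ agrees with the convergence of Section \ref{sec.pre} (\cite{GW}, \cite{KLP}). Let $\ga_j$ be a geodesic ray in a Cayley graph from $e$ to $\xi\in\partial\Ga$. The pairs $(\ga_j^{-1},\ga_j^{-1}\xi)$ accumulate only on pairs of distinct boundary points. By \eqref{eq.rankone}, the $\ga_j$ are therefore $R$-returns of $\xi$ for some $R$. Their times tend to infinity with bounded increments.

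Take a typical $(x,y)$, and let $\ga_j\in\Ga_1$ be such a ray for $\xi_1$. Using a ray in $\Ga_2$ for $\xi_2$, we see that Proposition \ref{prop.sync}(1) applies to the whole sequence $\ga_j$. By Proposition \ref{prop.sync}(2), $\mathcal G\ne\emptyset$, and we may assume \eqref{eq.normal}. By Corollary \ref{cor.small}, $X(\ga_j^{-1}p)\to0$. The elements $\ga_j^{-1}\ga_{j+1}$ lie in a finite set, so \eqref{eq.propagate} shows that
$$W:=\Ad(\ga_j)X(\ga_j^{-1}p)$$
does not depend on $j$ for large $j$. Set $\varepsilon=\exp W$. Then $g\in\hG\varepsilon$ and $\ga_j^{-1}\varepsilon\ga_j\to e$.

The adjoint orbit of $W$ has $0$ in its closure, so $\varepsilon$ is unipotent. The sequence $\varepsilon\ga_j$ converges both to $\varepsilon\xi_1$ and to $\xi_1$, so $\varepsilon$ fixes $\xi_1$. Thus $x^{-1}\varepsilon x$ is a unipotent element of $P_\theta$, and hence lies in $H$. We conclude that $y=gx\in\hG xH$. The sets $\{(\Ga_1x,\Ga_2g_0xh):x\in G,h\in H\}$, for $g_0\in\hG$, are $H$-invariant and countable in number. By ergodicity, one of them is conull.

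It remains to show that $\Ga_i$ has finite index in $\hG$. Fix three distinct points of $\La$. As $\Ga_i$ acts cocompactly on distinct triples, every coset in $\Ga_i\ba\hG$ has a representative $k$ which maps the fixed triple to a triple $(\la_1,\la_2,\la_3)$ in a fixed compact set of distinct triples. By \eqref{eq.D}, the three pairwise sums of the numbers $b(k^{-1},\la_1)$, $b(k^{-1},\la_2)$, $b(k^{-1},\la_3)$ are uniformly bounded. So the numbers themselves are uniformly bounded. By Lemma \ref{lem.bounded}, the representatives form a bounded subset of the discrete group $\hG$, and there are finitely many of them. \qed

\section{Excursions and measures of finite type}\label{sec.exc}

From now on, $\theta=\Pi$ and $H=N$. Let $\chi_i$ be the highest root of the simple ideal $\fg_i$. The operator norm of $\Ad(g)$ on $\fg_i$ is $e^{\chi_i(\mu(g))}$, and the Lie algebra of $Z(N)$ is the sum of the root spaces $\fg_{\chi_i}$.

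\subsection*{Return sequences}
Let $\Ga$ be a Zariski dense $\Pi$-transverse subgroup with a $(\Ga,\psi)$-conformal measure $\nu$ of finite type. By Definition \ref{def.finite}, there are $c,C>0$ such that
\begin{equation}\label{eq.positive}
\psi(\mu(\ga))\ge c|\ga|-C\quad\text{and}\quad\chi_i(\mu(\ga))\ge c|\ga|-C\quad\text{for all }\ga\in\Ga\text{ and all }i.
\end{equation}
Let $R>0$. By Lemma \ref{lem.nest}, there are $\ell_0,\kappa\ge1$, depending on $R$, with the following property. If $\ga,\ga'$ are $R$-returns of $\xi$ and $t:=t_\xi(\ga')-t_\xi(\ga)\ge\ell_0$, then $\psi$ and all the $\chi_i$ take values in $[t/\kappa,\kappa t]$ at $a_\xi(\ga')-a_\xi(\ga)$.

Suppose that $\xi$ has infinitely many $R$-returns. Its \emph{return sequence} is defined by setting $\ga_0=e$ and letting $\ga_{k+1}$ be an $R$-return of least time among those of time at least $t_\xi(\ga_k)+\ell_0$. Ties are broken by an enumeration of $\Ga$. We write
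$$t_k=t_\xi(\ga_k)\quad\text{and}\quad a_k=a_\xi(\ga_k).$$
Let $a:[0,\infty)\to\fa$ be the piecewise linear path with vertices $a(t_k)=a_k$. Then
\begin{equation}\label{eq.bilip}
\psi\circ a\text{ and all the }\chi_i\circ a\text{ have slopes in }[1/\kappa,\kappa].
\end{equation}
By Lemma \ref{lem.nest}, for every $R$-return $\ga$ of $\xi$, the vector $a_\xi(\ga)$ is within a bounded distance of some $a_k$.

\begin{lemma}\label{lem.tight}
For $\nu$-a.e. $\xi$, there is an integer $R$ such that $\xi$ has infinitely many $R$-returns and its return sequence satisfies
\begin{equation}\label{eq.tight}
\lim_{\ell\to\infty}\limsup_{T\to\infty}\frac1T\Leb\{t\in[0,T]:|t-t_k|>\ell\text{ for all }k\}=0.
\end{equation}
\end{lemma}

\begin{proof}
Choose $c>0$ so that
$$\mathcal C=\{(\xi,\eta,s)\in\La^{(2)}\times\R:D(\xi,\eta)\ge c,\ |s|\le1\}$$
has positive measure. The flow on $\Omega_\psi$ is ergodic and preserves a finite measure. So the Birkhoff theorem gives the following for a.e. $(\xi,\eta)$: the set of $s\ge0$ at distance more than $\ell$ from $\{s':(\xi,\eta,s')\in\Ga\mathcal C\}$ has a density which tends to $0$ as $\ell\to\infty$.

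Fix such a pair, and suppose that $(\xi,\eta,s)\in\ga\mathcal C$. Then $|s-\psi(a_\xi(\ga))|\le1$, and $b(\ga^{-1},\xi)+b(\ga^{-1},\eta)=O(1)$ by \eqref{eq.D}. By Lemma \ref{lem.two}, one of these two terms is $|\ga|+O(1)$. If it is the first, then $a_\xi(\ga)=-\mu(\ga^{-1})+O(1)$, and $s$ is bounded above by \eqref{eq.positive}. For large $s$ it is therefore the second. Then $t_\xi(\ga)=|\ga|+O(1)$, so $\ga$ is an $R$-return of $\xi$, with $R$ independent of $s$.

It follows that $\xi$ has infinitely many $R$-returns. It also follows that the set of $s\ge0$ at distance more than $\ell$ from all the $\psi(a_k)$ has upper density tending to $0$ as $\ell\to\infty$. By \eqref{eq.bilip}, this implies \eqref{eq.tight}.
\end{proof}

We also need the following standard consequence of Zariski density (cf. \cite{AMS}).

\begin{lemma}\label{lem.AMS}
There is $C_0>0$ such that for all $g\in G$, $\zeta\in\F$ and $X\in\fg$, some $f\in\Ga$ with $|f|\le C_0$ satisfies
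$$b(gf,\zeta)\ge|g|-C_0\quad\text{and}\quad\|\Ad(gf)X_i\|\ge e^{\chi_i(\mu(g))-C_0}\|X_i\|\quad\text{for all }i.$$
\end{lemma}

\begin{proof}
Consider operators $S$ on $V$ and $S_i$ on $\fg_i$ of norm one, a point $\zeta\in\F$, and unit vectors $X_i\in\fg_i$. The $G$-orbits of $v(\zeta)$ and $X_i$ span $V$ and $\fg_i$ respectively. So the conditions $Sfv(\zeta)\ne0$ and $S_i\Ad(f)X_i\ne0$ define nonempty Zariski open sets of $f\in G$, and some $f\in\Ga$ satisfies all of them. These data range over a compact set. Hence finitely many $f$ suffice, with a uniform lower bound on the norms. Apply this to the normalized operators given by $g$.
\end{proof}

\subsection*{Common returns}
Let $\Ga_i$ and $\nu_i$ be as in Theorem \ref{thm.main}, and let $\m$ be a joining. We use the notation of Section \ref{sec.limit}. By the absolute continuity of the marginals, Lemma \ref{lem.tight} applies to both $\xi_1$ and $\xi_2$ for a.e. $(x,y)$. Let $R=R(p)$ be the least integer it provides for $\xi_1=\xi(p)$. Let $\ga_k,t_k,a_k$ refer to the corresponding return sequence in $\Ga_1$, and set $q_k=\ga_k^{-1}p$.

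By \eqref{eq.tight}, for large $\ell$ the set of $t$ which are within $\ell$ of the return times of both sequences has lower density at least $1/2$. By Proposition \ref{prop.sync}(1), there is an integer $F_0=F_0(p)$ such that the set $I(p):=\{k:F(q_k)\le F_0\}$ satisfies
\begin{equation}\label{eq.density}
\liminf_{T\to\infty}\frac1T\,\#\{k\in I(p):t_k\le T\}>0.
\end{equation}
We take $F_0$ minimal. By Proposition \ref{prop.sync}(2), $\mathcal G\ne\emptyset$. Our hypotheses are preserved when $\Ga_2$ is conjugated, so we assume \eqref{eq.normal} from now on. By Corollary \ref{cor.small}, $X(q_k)$ is defined for large $k\in I(p)$ and tends to $0$.

\subsection*{Main proposition}

\begin{proposition}\label{prop.central}
For a.e. $(x,y)$, we have $y\in\hG\,x\,Z(N)$.
\end{proposition}

For $X\in\fg$ and $u\in\fa$, set
$$\varphi_X(u):=\max_i\big(\chi_i(u)+\log\|X_i\|\big)\in[-\infty,\infty).$$
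Up to a bounded error, this is $\log\|\Ad(w)X\|$ for a generic $w$ with $\mu(w)=u$. We will deduce Proposition \ref{prop.central} from the following bound on the displacements.

\begin{lemma}\label{lem.key}
For a.e. $p\in Y$, the numbers $\varphi_{X(q_k)}(a_k)$ do not tend to $+\infty$ as $k\to\infty$ in $I(p)$.
\end{lemma}

\begin{proof}
Suppose that they tend to $+\infty$ on a set $E$ of positive measure.

\medskip
\noindent\textbf{Step 1: uniform constants.}
Shrinking $E$, we may assume that $E\subset Y_L$ and that $R$ is constant on $E$. This fixes $\kappa$. Put $\epsilon=1/(2+4\kappa^2)$. By \eqref{eq.tight}, \eqref{eq.density} and Egorov's theorem, we may shrink $E$ again so that, for some $\ell\ge1$ and $c>0$, the following hold uniformly in $p\in E$:
\begin{itemize}
\item for all large $T$, the set of $t\in[0,T]$ at distance more than $\ell$ from all the $t_k$ has measure at most $\epsilon T$;
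\item for all large $T$, $\#\{k\in I(p):t_k\le T\}\ge2cT$;
\item $X(q_k)\to0$ and $\varphi_{X(q_k)}(a_k)\to+\infty$ as $t_k\to\infty$ with $k\in I(p)$.
\end{itemize}
Let $E_T$ be the set of $p\in E$ such that $t_n\in[T,T+1)$ for some $n\in I(p)$. This $n$ is unique because $\ell_0\ge1$. Integrating the second item over $E$, we find arbitrarily large integers $T$ with
\begin{equation}\label{eq.ET}
\tm(E_T)\ge c\,\tm(E).
\end{equation}
Below, $T$ is such an integer, and implied constants do not depend on $T$ or $p$. Let $C_2$ be the constant in \eqref{eq.top} below; it depends only on $\Ga_1$ and $R$. Set
$$\beta=\log r_0-2\kappa\ell-C_2\quad\text{and}\quad r=r_0e^{-4\kappa\ell-2C_2}.$$

\medskip
\noindent\textbf{Step 2: choosing the cuts.}
Let $p\in E_T$, with $n$ as above. Write $q=q_n$, $X=X(q)$ and $\varphi=\varphi_X$. For large $T$ we have $X\ne0$ and $\varphi(0)<\beta<\varphi(a_n)$. Extend the path $a$ to $[-t_n,0]$ by $a(s-t_n)=a(s)-a_n$. Accordingly, set $t_{k-n}=t_k-t_n$ and $a_{k-n}=a_k-a_n$ for $0\le k\le n$.

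By \eqref{eq.bilip}, the function $\varphi(a(s)-a(s'))$ increases in $s$ and decreases in $s'$, at rates in $[1/\kappa,\kappa]$. It equals $\varphi(0)$ at $s'=s$, and $\varphi(a_n)$ at $s'=s-t_n$. So for each $s\in[0,t_n]$ there is a unique $s'\in(s-t_n,s)$ with
$$\varphi(a(s)-a(s'))=\beta.$$
The map $s\mapsto s'$ is $\kappa^2$-bi-Lipschitz, and $t_n-(s-s')\ge(\varphi(a_n)-\beta)/\kappa$.

By the first item in Step 1, both $s$ and $s'$ are within $\ell$ of $\{t_k:|k|\le n\}$ for all $s$ outside a set of measure at most $(\epsilon+2\kappa^2\epsilon)t_n=t_n/2$. Round $s$ and $s'$ to the nearest of these times, downwards in case of a tie. We obtain at least $T/(4\ell)$ indices $k\in[0,n]$, which we call \emph{admissible}, for which some $k'\in[k-n,k]$ satisfies
\begin{equation}\label{eq.cut}
|\varphi(a_k-a_{k'})-\beta|\le2\kappa\ell\quad\text{and}\quad t_n-(t_k-t_{k'})\ge\frac{\varphi(a_n)-\beta}{\kappa}-2\ell.
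\end{equation}
For each admissible $k$, we take the least such $k'$.

\medskip
\noindent\textbf{Step 3: permuting the pieces.}
We factor $\ga_n=g_1g_2g_3$ and define $u,w\in\Ga_1$ as follows.
\begin{itemize}
\item If $k'\ge0$, let $g_1=\ga_{k'}$, $g_2=\ga_{k'}^{-1}\ga_k$, $g_3=\ga_k^{-1}\ga_n$, and set
$$u=g_1f_1\,g_3f_2,\qquad w=g_2f_3.$$
\item If $k'<0$, let $g_1=\ga_k$, $g_2=\ga_k^{-1}\ga_{k'+n}$, $g_3=\ga_{k'+n}^{-1}\ga_n$, and set
$$u=g_2f_1,\qquad w=g_1f_2\,g_3f_3.$$
\end{itemize}
In both cases $uw=h_1f_1h_2f_2h_3f_3$, where $(h_1,h_2,h_3)$ is a permutation of $(g_1,g_2,g_3)$. The elements $f_j$ are chosen from right to left by Lemma \ref{lem.AMS}. Namely, if $w'$ is the product of the factors to the right of $f_j$, we apply the lemma to $h_j$, $w'\xi(q)$ and $\Ad(w')X$, and take the first suitable element of $\Ga_1$. We define
$$\phi_k(p):=uwq.$$
The map $\phi_k$ is piecewise in $\Ga_1$ on the set of $p\in E_T$ for which $k$ is admissible.

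By \eqref{eq.shadow}, each factor $h_jf_j$ contributes $\mu(h_j)+O(1)$ to $\sigma(uw,\xi(q))$. By Lemma \ref{lem.nest}(1), each $\mu(g_j)$ is the corresponding increment of the path $a$, up to a bounded error. Therefore
\begin{equation}\label{eq.cocycles}
\sigma(uw,\xi(q))=a_n+O(1)\quad\text{and}\quad\sigma(w,\xi(q))=a_k-a_{k'}+O(1).
\end{equation}
Since $\tau(p)=\tau(q)+a_n$, the point $p'=\phi_k(p)$ lies in $Y_{L'}$ for a constant $L'$. By the first inequality of Lemma \ref{lem.AMS} and the subadditivity of $|\cdot|$, the three products
\begin{equation}\label{eq.three}
h_1f_1,\qquad h_1f_1h_2f_2,\qquad uw
\end{equation}
are $R'$-returns of $p'$, for a constant $R'$. Their times are at most $T+O(1)$. One of the first two is $u$, and its time is $t_n-(t_k-t_{k'})+O(1)$. By \eqref{eq.cut} and Step 1, this time tends to infinity with $T$, uniformly in $p$ and $k$.

By the second inequality of Lemma \ref{lem.AMS}, each factor $h_jf_j$ multiplies the norm of the $\fg_i$-component of the vector to which it is applied by $e^{\chi_i(\mu(h_j))+O(1)}$. Hence
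\begin{equation}\label{eq.top}
\big|\log\|\Ad(w)X\|-\varphi(a_k-a_{k'})\big|\le C_2,
\end{equation}
where $C_2$ depends only on $C_0$ and the constants of Lemma \ref{lem.nest} for $R$. Together with \eqref{eq.cut}, this gives $r\le\|\Ad(w)X\|\le r_0$. By \eqref{eq.propagate}, the displacement of $u^{-1}p'=wq$ is defined and has norm at least $r$.

For $t>0$, let $\mathcal B_t$ be the set of $p'\in Y_{L'}$ having an $R'$-return $u$ of time at least $t$ such that $X(u^{-1}p')$ is defined and has norm at least $r$. By Corollary \ref{cor.small}(2) and \eqref{eq.finite},
\begin{equation}\label{eq.bad}
\tm(\mathcal B_t)\to0\quad\text{as }t\to\infty.
\end{equation}
We have shown that, for any fixed $t$ and all large $T$, every $\phi_k$ takes values in $\mathcal B_t$.

\medskip
\noindent\textbf{Step 4: counting preimages.}
We claim that for each $p'$ there are $O(T)$ pairs $(p,k)$ with $\phi_k(p)=p'$. Put $\xi'=\xi(p')$. The return $uw$ has time $T+O(1)$, so there are $O(1)$ choices for it by Lemma \ref{lem.nest}(2). It determines $q$, and hence $\varphi$. By \eqref{eq.cut} and \eqref{eq.cocycles}, the return $u$ satisfies
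$$\varphi\big(a_{\xi'}(uw)-a_{\xi'}(u)\big)=\beta+O(1).$$
Suppose that $u_1,u_2$ are two $R'$-returns with this property, and $t_{\xi'}(u_1)\le t_{\xi'}(u_2)$. By Lemma \ref{lem.nest}(1), the two values of $\varphi$ differ by at least $\min_i\chi_i(\mu(u_1^{-1}u_2))-O(1)$. So $|u_1^{-1}u_2|=O(1)$ by \eqref{eq.positive}, and there are $O(1)$ choices for $u$.

There are $O(T)$ choices for the remaining return in \eqref{eq.three}, again by Lemma \ref{lem.nest}(2). There are $O(1)$ choices for $f_1,f_2,f_3$ and for the case in Step 3. These data determine $g_1,g_2,g_3$, hence $p=g_1g_2g_3q$ and $\ga_k$, and hence $k$. This proves the claim.

Summing \eqref{eq.transport} over $k$ and using \eqref{eq.ET}, we obtain
$$\frac{T}{4\ell}\,c\,\tm(E)\le\sum_k\tm\{p\in E_T:k\text{ is admissible}\}\le CT\,\tm(\mathcal B_t),$$
where $C$ is independent of $T$ and $t$. This contradicts \eqref{eq.bad}.
\end{proof}

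\subsection*{Proof of Proposition \ref{prop.central}}
Recall that $a_k=\mu(\ga_k)+O(1)$. By Lemma \ref{lem.key}, for a.e. $p$ there is an infinite set of indices $k\in I(p)$ along which the vectors $e^{\chi_i(\mu(\ga_k))}X(q_k)_i$ are bounded for every $i$. Since $\ga_k\to xP$, the Cartan decomposition shows that every limit of the operators $e^{-\chi_i(\mu(\ga_k))}\Ad(\ga_k)$ on $\fg_i$ has image $\Ad(x)\fg_{\chi_i}$. Along a subsequence, we therefore have
$$W_k:=\Ad(\ga_k)X(q_k)\to\Ad(x)Z\quad\text{for some }Z\in\operatorname{Lie}Z(N).$$
As $g\ga_k\in\hG\exp X(q_k)$, we have $g\exp(-W_k)\in\hG$. Passing to the limit gives $g\in\hG\,x(\exp Z)x^{-1}$. Thus $y=gx\in\hG\,x\exp Z$. \qed

\section{Classification of joinings}\label{sec.proof}

We keep the notation of Section \ref{sec.exc} and the normalization \eqref{eq.normal}. Let $z=\exp Z\in Z(N)$. The Iwasawa decomposition gives $\|\Ad(h)Z_i\|=e^{\chi_i(\sigma(h,P))}\|Z_i\|$ for all $h\in G$. Since $\sigma(\ga_k^{-1}x,P)=\sigma(x,P)-a_k$, it follows from \eqref{eq.bilip} that
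\begin{equation}\label{eq.contract}
\ga_k^{-1}xzx^{-1}\ga_k\to e.
\end{equation}
As $\hG$ is discrete, we deduce that
\begin{equation}\label{eq.unique}
\hG\cap xZ(N)x^{-1}=\{e\}\quad\text{for $\nu_1$-a.e. }xP.
\end{equation}

\subsection*{Proof of Theorem \ref{thm.main}}
By Proposition \ref{prop.central}, for a.e. $(x,y)$ we can write $y=g_0xz$ with $g_0\in\hG$ and $z\in Z(N)$. By \eqref{eq.unique}, this expression is unique. So $z$ and the double coset $\Ga_2g_0\Ga_1$ are $N$-invariant measurable functions on $\Ga_1\ba G\times\Ga_2\ba G$. By ergodicity, they are a.e. constant. We fix these $g_0$ and $z$, and set $\Delta=\Ga_1\cap g_0^{-1}\Ga_2g_0$.

The $N$-equivariant map $\Delta x\mapsto(\Ga_1x,\Ga_2g_0xz)$ is injective and its image is conull. Hence $\m$ is the image of an $N$-invariant ergodic measure $\m_\Delta$ on $\Delta\ba G$. This measure projects to the first marginal of $\m$. So it is Radon, and it is absolutely continuous with respect to the Burger-Roblin measure of $\nu_1$ on $\Delta\ba G$.

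\medskip
\noindent\textbf{The limit set of $\Delta$ is $\La$.}
For a.e. $p=(xN,\Ga_2g)\in Y$, there is a unique coset $c(p)=\Delta\ga\in\Delta\ba\Ga_1$ with $g\in\Ga_2g_0\ga xzx^{-1}$. We have $c(wp)=c(p)w^{-1}$ for $w\in\Ga_1$. In particular, the set $\{p:c(p)=\Delta\}$ has positive measure.

Take a typical $p$ in this set, with $g=g_0xzx^{-1}$. For $k\in I(p)$, there are $\delta_k\in\Ga_2$ such that
$$\delta_k^{-1}g\ga_k=(\delta_k^{-1}g_0\ga_k)(\ga_k^{-1}xzx^{-1}\ga_k)$$
is bounded. By \eqref{eq.contract}, the elements $\delta_k^{-1}g_0\ga_k\in\hG$ take finitely many values. If $k$ and $k'$ give the same value, then $\ga_k\ga_{k'}^{-1}\in\Delta$. Thus there is a finite set $J\subset\Ga_1$ such that
\begin{equation}\label{eq.cosets}
\ga_k\in\Delta J\quad\text{for all }k\in I(p).
\end{equation}
Choose $\ga_*\in J$ such that $\ga_k\in\Delta\ga_*$ for infinitely many $k$. Let $U$ be an open set meeting $\La$. We apply Proposition \ref{prop.cover} along these $k$ to the function $p\mapsto\min\{|\ga|:\ga\in c(p)\}$. It gives $u_k\in\Ga_1$ with $|u_k|\to\infty$ and $u_k^-\in U$ such that the cosets $\Delta\ga_*u_k^{-1}$ lie in a finite set. So the limit set of $\Delta$ meets $\ga_*\overline U$. As $U$ is arbitrary, this limit set is $\La$.

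\medskip
\noindent\textbf{The index of $\Delta$ is finite.}
By \eqref{eq.density} and \eqref{eq.cosets}, there are $R$, a finite set $J\subset\Ga_1$ and a set $\La'\subset\La$ with $\nu_1(\La')>0$, such that the sequence of $R$-returns $\ga_k$ of each $\xi\in\La'$ satisfies
\begin{equation}\label{eq.Ddensity}
\liminf_{T\to\infty}\frac1T\,\#\{k:t_k\le T,\ \ga_k\in\Delta J\}>0.
\end{equation}
By conformality and \eqref{eq.shadow}, the set of $\xi$ having $\ga$ as an $R$-return has $\nu_1$-measure $O(e^{-\psi_1(\mu(\ga))})$. The Borel-Cantelli lemma gives
$$\sum_{\ga\in\Delta}e^{-\psi_1(\mu(\ga))}=\infty.$$
The $\psi_1$-critical exponent of $\Ga_1$ is $1$ \cite{KOW}, and hence so is that of $\Delta$.

We now use the Hopf-Tsuji-Sullivan dichotomy of Canary-Zhang-Zimmer \cite{CZZ1}, which does not require Zariski density. It states that if the $\psi$-Poincar\'e series of a non-elementary transverse group diverges at its critical exponent $1$, then the group acts ergodically on pairs of limit points, with respect to the product of its $\psi$- and $(\psi\circ\opp)$-conformal measures on the limit set. Since the limit set of $\Delta$ is $\La$, the translation flow on $\Delta\ba(\La^{(2)}\times\R)$ is ergodic for the lift of the Bowen-Margulis-Sullivan measure of $\nu_1$.

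Let $\xi\in\La'$ and $\eta\in\La-\{\xi\}$. By \eqref{eq.sep}, the points $(\xi,\eta,s)$ with $|s-\psi_1(a_k)|\le1$ for some $\ga_k\in\Delta J$ project into a compact subset of $\Delta\ba(\La^{(2)}\times\R)$. By \eqref{eq.Ddensity} and \eqref{eq.bilip}, these $s$ have positive lower density. For an ergodic flow preserving an infinite Radon measure, almost every orbit visits every compact set with density zero. So the lifted measure is finite, and $[\Ga_1:\Delta]<\infty$. Exchanging the two factors shows that $[g_0^{-1}\Ga_2g_0:\Delta]<\infty$. This proves (1).

\medskip
\noindent\textbf{Identification of the measures.}
By (1), $\Delta$ is a Zariski dense $\Pi$-hypertransverse subgroup, and $\nu_1$ is of divergence type for it. By \cite[Theorem 1.13]{Kim}, the Burger-Roblin measure of $\nu_1$ on $\Delta\ba G$ is a finite sum of $N$-ergodic measures. The measure $\m_\Delta$ is invariant, ergodic and absolutely continuous with respect to this sum. So it is a multiple of one of the summands, which proves (3).

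The second marginal of $\m$ is absolutely continuous with respect to $m^{\BR}_{\nu_2}$. Hence $\nu_1$ and $(g_0^{-1})_*\nu_2$ are not mutually singular. The latter is equivalent to a $(\Delta,\psi_2)$-conformal measure of divergence type. By \cite[Theorem 1.6]{Kim}, $\Delta$-conformal measures of divergence type with distinct linear forms are mutually singular. So $\psi_1=\psi_2$, and (2) follows from the uniqueness of conformal measures of divergence type. \qed

\subsection*{Proof of Theorem \ref{thm.iso}}
The measure $\Phi_*m^{\BR}_{\nu_1}$ is $\sigma$-finite, $N$-invariant and equivalent to $m^{\BR}_{\nu_2}$. Its density is constant on each of the finitely many $N$-ergodic components, so it is Radon. Therefore the image of an $N$-ergodic component of $m_{\nu_1}^{\BR}$ under $\operatorname{id}\times\Phi$ is an ergodic joining. Theorem \ref{thm.main} provides $g_0$ and $\Delta$, and proves the first claim. It also shows that
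$$G_0:=\{x\in G:\Phi(\Ga_1x)=\Ga_2g_0xz\text{ for some }z\in Z(N)\}$$
is not null for the lift of $m^{\BR}_{\nu_1}$ to $G$.

Up to null sets, $G_0$ is left $\Delta$-invariant and right $N$-invariant. If $\Phi$ is $M$-equivariant, it is also right $M$-invariant, because $M$ normalizes $Z(N)$. The Burger-Roblin measure on $\Delta\ba G$ is $NM$-ergodic, and it is $N$-ergodic if $P$ is connected \cite{Kim}. Under either hypothesis, $G_0$ is thus conull.

Let $\ga\in\Ga_1$. For a.e. $x$, both $x$ and $\ga x$ lie in $G_0$. Hence
$$g_0^{-1}\delta g_0\ga\in xZ(N)x^{-1}\quad\text{for some }\delta\in\Ga_2.$$
This element preserves $\La_1$, so it is trivial by \eqref{eq.unique}. Therefore $g_0\Ga_1g_0^{-1}\subset\Ga_2$. As $(g_0)_*\nu_1$ is equivalent to $\nu_2$, the graph of $\Phi^{-1}$ is described in the same way by $g_0^{-1}$, and the same argument gives the opposite inclusion. Finally, by \eqref{eq.unique}, the element $z$ is uniquely determined by $\Ga_1x$ and is an $N$-invariant function. So it is constant on each $N$-ergodic component. \qed

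\end{document}
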